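\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\pts}{\mathcal P}
\newcommand{\ptss}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sets with few distinct distances have $O(n^{3/4+\eps})$ points\\ on every line and circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $n$ points in the plane determine at most $n/5$ distinct distances, then every line and every circle contains $O(n^{3/4+\eps})$ of them, for any $\eps>0$. Sheffer, Zahl, and de Zeeuw obtained the exponents $7/8$ for lines and $5/6$ for circles, and Raz, Roche-Newton, and Sharir reduced the first of these to $43/52$.

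For lines, the problem becomes one of incidences with a multiset of hyperbolas. We control the multiplicities through a second incidence problem, involving parabolas, in which all $n$ points take part. We handle both problems with a bound of Szemer\'edi--Trotter type for very rich curves, which we prove by repeatedly improving an estimate for lenses. For circles, the result follows from an incidence theorem of Sharir and Zahl.
\end{abstract}

\section{Introduction}

For a finite set $\pts\subset\RR^2$, we write $D(\pts)$ for the number of distinct distances between its points. Erd\H os \cite{Er46} observed that a square section of the integer lattice with $n$ points has $D(\pts)=O(n/\sqrt{\log n})$, and Guth and Katz \cite{GK} proved that every set of $n$ points has $D(\pts)=\Omega(n/\log n)$. Much less is understood about the sets for which $D(\pts)$ is close to the minimum. Erd\H os \cite{Er86} expected them to resemble lattices. If so, no line or circle should contain many more than $\sqrt n$ of their points.

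Sheffer, Zahl, and de Zeeuw \cite{SZZ} proved the first result of this kind. They showed that when $D(\pts)=o(n)$, each line contains $O(n^{7/8})$ points of $\pts$ and each circle contains $O(n^{5/6})$. Raz, Roche-Newton, and Sharir \cite{RRS} replaced the bound for lines by $O(n^{43/52}\operatorname{polylog} n)$, assuming only that $D(\pts)\le n/5$. Our main result lowers the exponent from $43/52\approx0.827$ to $3/4+\eps$.

\begin{theorem}\label{th:lines}
Let $\pts$ be a set of $n$ points in $\RR^2$ with $D(\pts)\le n/5$. Then, for every $\eps>0$, each line contains $O_\eps(n^{3/4+\eps})$ points of $\pts$.
\end{theorem}

The same bound holds for circles.

\begin{theorem}\label{th:circles}
Let $\pts$ be a set of $n$ points in $\RR^2$ with $D(\pts)\le n/5$. Then, for every $\eps>0$, each circle contains $O_\eps(n^{3/4+\eps})$ points of $\pts$.
\end{theorem}

Neither theorem survives if the hypothesis is relaxed to $D(\pts)=O(n)$, as equally spaced points on a line or a circle show. Other curves have no such examples. Improving a theorem of Pach and de Zeeuw \cite{PZ}, Solymosi and Zahl \cite{SoZ} showed that $m$ points on a curve of degree $d$ that contains no line or circle determine $\Omega_d(m^{3/2})$ distances. Treating the components of a curve one at a time, we obtain the following.

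\begin{corollary}
If $|\pts|=n$ and $D(\pts)\le n/5$, then each algebraic curve of degree $d$ contains $O_{d,\eps}(n^{3/4+\eps})$ points of $\pts$, for every $\eps>0$.
\end{corollary}

These results fall short of the conjectured exponent, which we have not been able to reach.

\begin{conjecture}[Sheffer, Zahl, and de Zeeuw \cite{SZZ}]\label{con:main}
If $|\pts|=n$ and $D(\pts)=o(n)$, then each curve of constant degree contains $O(n^{1/2+\eps})$ points of $\pts$, for every $\eps>0$.
\end{conjecture}

We now outline the proofs. As in \cite{SSS,SZZ,RRS}, we count the quadruples $(a,b,p,q)$ with $\|ap\|=\|bq\|$, where $a$ and $b$ lie on the heavy curve, and we interpret them as incidences between the pairs $(a,b)$ and curves indexed by the pairs $(p,q)$. For a circle these curves are distinct. Theorem \ref{th:circles} then needs no new idea: it suffices to insert a later incidence bound of Sharir and Zahl \cite{ShZ} into the argument of \cite{SZZ}.

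For a line the curves are hyperbolas, and many pairs $(p,q)$ may give the same one. In \cite{SZZ,RRS} this multiplicity is bounded by the number of points on a perpendicular line, which is estimated by a sum-product inequality. We use more of the information that a large multiplicity carries. It means that the squared coordinates along a perpendicular line $\ell'$ have additive structure, and the distances from $\ell'$ to all of $\pts$ then produce many rich parabolas. The hyperbolas and the parabolas are both counted by the following theorem.

\begin{theorem}\label{th:rich}
Let $\eps>0$ and $k\ge3$, and let $\ptss$ be a set of at most $M$ points in $\RR^2$, where $M\le k^{3-\eps}$. The number of parabolas with a vertical axis that contain at least $k$ points of $\ptss$ is
\[
O_\eps\left(k^{\eps}\left(\frac{M^2}{k^3}+\frac Mk\right)\right).
\]
The same holds for hyperbolas whose asymptotes are parallel to the axes.
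\end{theorem}

Bounds of this form are obtained by cutting curves into pseudo-segments, which amounts to counting lenses. The work of Aronov and Sharir \cite{AS}, Agarwal et al.\ \cite{ANPPSS}, and Marcus and Tardos \cite{MT} covers the range $M\le k^{5/2}$. A recent theorem of Chan and Zheng \cite{CZ} extends this to $M\le k^{21/8}$ for parabolas and circles. We need the whole range $M\le k^{3-\eps}$, so we give a proof. It borrows from \cite{CZ} the idea of combining vertical slabs with a polynomial partition of the space of curves.

Section \ref{sec:prelims} collects the tools that we use. Sections \ref{sec:lines} and \ref{sec:circles} contain the proofs of Theorems \ref{th:lines} and \ref{th:circles}, and Section \ref{sec:rich} contains the proof of Theorem \ref{th:rich}.

\section{Preliminaries}\label{sec:prelims}

The two families of curves in Theorem \ref{th:rich} consist of graphs of the functions
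\begin{equation}\label{eq:families}
f_\theta(x)=\theta_1x^2+\theta_2x+\theta_3
\qquad\text{and}\qquad
f_\theta(x)=\frac{\theta_1x+\theta_2}{x-\theta_3},
\end{equation}
where $\theta\in\RR^3$ is the \emph{parameter} of the curve. Two distinct curves of one family meet at most twice, counting multiplicity. If both are defined on a closed interval $I$ and cross twice above its interior, we say that they \emph{form a lens in $I$}. The open interval between the two crossings is the \emph{range} of the lens. The \emph{lower} curve of the lens is the one that is lower at both ends of $I$, and the other is its \emph{upper} curve.

We use the next theorem only when the polynomials that define the curves lie in a fixed vector space of dimension $s+1$.

\begin{theorem}[Sharir and Zahl \cite{ShZ}]\label{th:SZ}
Consider $M$ points and $N$ algebraic curves in $\RR^2$. Suppose that the curves belong to a fixed $s$-dimensional family and that no two of them share a component. For every $\eps>0$, the number of incidences is
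\[
O\left(M^{\frac{2s}{5s-4}}N^{\frac{5s-6}{5s-4}+\eps}+M^{2/3}N^{2/3}+M+N\right),
\]
where the constant depends on $\eps$ and on the family.
\end{theorem}

The following is \cite[Lemma 3.3]{ANPPSS}; see also \cite[Fact 2.6]{CZ}. It is stated there for graphs over $\RR$, and graphs over an interval can be extended by horizontal rays.

\begin{theorem}[Agarwal et al.\ \cite{ANPPSS}]\label{th:complete}
Let $R$ and $B$ be finite sets of graphs of continuous functions on a closed interval, any two of which meet in at most two points and cross there. Suppose that each curve of $R$ is below each curve of $B$ at both ends and crosses it twice. Let $E\subset R\times B$ be a set of lenses in which lenses with a common curve have disjoint ranges. Then $|E|=O((|R|+|B|)^{4/3})$.
\end{theorem}

\begin{theorem}[Guth and Katz \cite{GK}]\label{th:partition}
Given $N$ points in $\RR^3$ and $L\ge1$, there is a non-zero polynomial $g$ of degree $O(L)$ such that each \emph{cell}, that is, each connected component of $\{g\ne0\}$, contains at most $N/L^3$ of the points.
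\end{theorem}

We also use several standard facts, for which we refer to \cite{Mat}.
\begin{itemize}
\item If $g$ has degree $O(L)$, then $\{g\ne0\}\subset\RR^d$ has $O_d(L^d)$ components.
\item A bipartite graph with parts of sizes $u,v$ and no $4$-cycle has $O(u\sqrt v+v)$ edges.
\item A simple graph on $M$ vertices that is drawn with $X$ crossings has $O(M+M^{2/3}X^{1/3})$ edges (the crossing lemma).
\item The lower envelope of $v$ graphs over an interval, any two crossing at most twice, has at most $2v-1$ arcs.
\item Given $v$ graphs over an interval, any two crossing at most once, and $\rho\ge1$, there is a \emph{cutting} into $O(\rho^2)$ regions, each crossed by at most $v/\rho$ of the graphs \cite{CF}.
\end{itemize}

We end the section with two combinatorial lemmas. The first is the usual range tree decomposition.

\begin{lemma}\label{le:dominance}
Consider $N\ge2$ graphs over a closed interval $I$, no two of which meet above an end of $I$. There are pairs of subsets $(U_i,V_i)$ with the following properties. Each curve lies in $O(\log^2N)$ of the subsets, and $u$ is below $v$ at both ends of $I$ if and only if $(u,v)\in U_i\times V_i$ for some $i$.
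\end{lemma}

\begin{proof}
Halve the set repeatedly, according to the order at the left end. Each pair is separated by one of the halvings, and each curve takes part in $O(\log N)$ of them. For each set that was halved, do the same according to the order at the right end. Each of these second halvings gives a pair $(U_i,V_i)$: the curves that were in the lower half both times, and those that were in the upper half both times.
\end{proof}

The second lemma converts a bound for matchings in a random sample into a bound for degrees, in the spirit of Clarkson and Shor \cite{CS}.

\begin{lemma}\label{le:sample}
Let $G_1,\dots,G_q$ and $H$ be graphs on a common vertex set, and let $c_1,c_2$ be positive integers, possibly equal. Each vertex $v$ has a \emph{cap} $c(v)\in\{c_1,c_2\}$. Suppose that each edge of each $G_i$ joins a vertex of cap $c_1$ to a vertex of cap $c_2$ and is not an edge of $H$, and that $H$ has maximum degree at most $\min\{c_1,c_2\}$.

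Form a set $S$ by choosing each vertex $v$ independently with probability $c(v)/(8c_1c_2)$. Let $\mu$ be the largest total size of matchings in $G_1,\dots,G_q$ whose vertices together form a subset of $S$ that is independent in $H$. Then one can delete vertices from each $G_i$, so that every remaining degree is smaller than the cap of its vertex, and the caps of the deleted vertices, summed over all $i$, total at most $256c_1c_2\,\EE\mu$.
\end{lemma}

\begin{proof}
Let $F_i$ be a maximal set of edges of $G_i$ in which no degree exceeds its cap, and delete the vertices whose degree in $F_i$ equals their cap. These caps total at most $2|F_i|$. By maximality every remaining edge is in $F_i$, so the remaining degrees are as required.

Keep an edge of $F_i$ if both of its ends are in $S$ and no other neighbor of either end, in $F_i$ or in $H$, is in $S$. Both ends are chosen with probability $1/(64c_1c_2)$, and the expected number of other chosen neighbors is at most $4/8$. The edges that we keep form matchings as in the definition of $\mu$. Hence $\EE\mu\ge\sum_i|F_i|/(128c_1c_2)$.
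\end{proof}

\section{The proof of Theorem \ref{th:lines}}\label{sec:lines}

Let $\ell$ be a line that contains $m$ points of $\pts$. We take $\ell$ to be the $x$-axis, and let $A$ be the set of $x$-coordinates of these points. Fix $0<\eps\le1/4$. We may assume that $n$ is large and that $m\ge n^{3/4+\eps}$. Let $\Delta$ be the set of squared distances of $\pts$, including $0$. Then
\[
m\le|\Delta|\le n/5+1.
\]

Consider the quadruples $(a,b,p,q)\in A^2\times\pts^2$ that satisfy
\begin{equation}\label{eq:quad}
(a-p_x)^2+p_y^2=(b-q_x)^2+q_y^2.
\end{equation}
By the Cauchy--Schwarz inequality, there are at least $m^2n^2/|\Delta|\ge\frac92m^2n$ of them. At most $4m^2n$ have $p_y^2=q_y^2$, since then $a,b,p$ leave at most four choices for $q$. So at least $m^2n/2$ of the quadruples have $p_y^2\ne q_y^2$.

For a pair with $p_y^2\ne q_y^2$, equation \eqref{eq:quad} says that the point $(a-b,a+b)$ lies on the hyperbola
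\[
\gamma_{pq}:\quad (x-p_x+q_x)(y-p_x-q_x)=q_y^2-p_y^2.
\]
This hyperbola determines $p_x$, $q_x$, and $q_y^2-p_y^2$. Its \emph{multiplicity} is the number of pairs $(p,q)$ that define it.

\begin{lemma}\label{le:mult}
For every $\nu\ge1$, the number of pairs $(p,q)$ for which $\gamma_{pq}$ has multiplicity at least $\nu$ is $O_\eps(n^{5/2+\eps}/\nu)$.
\end{lemma}

\begin{proof}
Fix two vertical lines, possibly equal, and let $S$ and $S'$ be the sets of squared $y$-coordinates of the points of $\pts$ on them. Let $W$ be the set of numbers that have at least $\nu/4$ representations $s-s'$ with $s\in S$ and $s'\in S'$. Let $X$ be the number of pairs $(s,s')$ with $s-s'\in W$. Each element of $S$ or $S'$ comes from at most two points, so it suffices to prove that
\begin{equation}\label{eq:twolines}
X=O_\eps\left(\frac{|S||S'|\,n^{1/2+\eps}}{\nu}\right)
\end{equation}
and to sum over the pairs of lines.

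By symmetry we may assume that $|S'|\le|S|$. We may also assume that $X>0$, so that $\nu\le4|S'|$. Note that $|W|\le4X/\nu$. We set
\[
k=\frac{X}{2|S'|}\le n\qquad\text{and}\qquad M=\frac{4Xn}{\nu}\ge n.
\]
If $M>k^{3-\eps}$, then $k^3\le Mn^\eps$, and so
\[
X^2=O\left(\frac{n^{1+\eps}|S'|^3}{\nu}\right)=O\left(\frac{n^{1+\eps}|S'|^4}{\nu^2}\right).
\]
This gives \eqref{eq:twolines}. We may therefore assume that $M\le k^{3-\eps}$.

Let $C$ be the set of $c\in S'$ for which at least $k$ elements $s\in S$ satisfy $s-c\in W$. The elements of $C$ account for at least $X/2$ pairs, so $|C|\ge X/(2|S|)$. Define
\[
\ptss=\{(\delta-w,\,w):\delta\in\Delta,\ w\in W\},
\]
which has at most $M$ points. Let $x=x_0$ be the line from which $S$ comes. For $c\in C$ and $z\in\pts\setminus\ell$, consider the parabola
\[
y=\frac{(x-\xi)^2}{4z_y^2}-c,\qquad\text{where}\quad \xi=(x_0-z_x)^2+z_y^2+c.
\]
Suppose that $(x_0,t)\in\pts$ and that $w=t^2-c\in W$. The number $\delta=(x_0-z_x)^2+(t-z_y)^2$ is in $\Delta$, and $\delta-w=\xi-2z_yt$. Thus $(\delta-w,w)$ lies on the parabola, which therefore contains at least $k$ points of $\ptss$.

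The parabola determines $c$, $z_y^2$, and $(x_0-z_x)^2$, so it arises from at most four pairs $(c,z)$. We have obtained at least $|C|n/8$ distinct parabolas. Theorem \ref{th:rich} gives
\[
\frac{Xn}{|S|}=O_\eps\left(n^\eps\left(\frac{M^2}{k^3}+\frac Mk\right)\right)
=O_\eps\left(\frac{n^{2+\eps}|S'|^3}{\nu^2X}+\frac{n^{1+\eps}|S'|}{\nu}\right).
\]
Whichever term on the right is larger, \eqref{eq:twolines} follows.
\end{proof}

Call the number of points $(a-b,a+b)$ on $\gamma_{pq}$, with $a,b\in A$, the \emph{richness} of $\gamma_{pq}$. It is at most $2m$. The pairs of richness less than $m^2/(4n)$ contribute at most $m^2n/4$ quadruples. By dyadic pigeonholing, there are $r\ge m^2/(4n)$ and $\nu\ge1$ such that the number $Y$ of pairs $(p,q)$ with richness in $[r,2r)$ and multiplicity in $[\nu,2\nu)$ satisfies
\begin{equation}\label{eq:lower}
Yr=\Omega\left(m^2n/\log^2n\right).
\end{equation}

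The assumption $m\ge n^{3/4+\eps}$ implies that $n\le m^{4/3-\eps}$. Hence $r\ge m^{2/3+\eps}/4$, and $m^2\le r^{3-\eps}$ for large $n$. Since $r\le 2m$, Theorem \ref{th:rich} shows that there are $O_\eps(n^\eps m^4/r^3)$ distinct hyperbolas of richness at least $r$. Together with Lemma \ref{le:mult}, this gives the two bounds
\[
Y=O_\eps\left(\frac{\nu\, n^\eps m^4}{r^3}\right)
\qquad\text{and}\qquad
Y=O_\eps\left(\frac{n^{5/2+\eps}}{\nu}\right).
\]
Multiplying them and comparing with \eqref{eq:lower}, we get $r=O_\eps(n^{1/2+2\eps}\log^4n)$. Since $m^2\le4nr$, we conclude that $m=O_\eps(n^{3/4+\eps}\log^2n)$. As $\eps$ is arbitrary, the theorem follows. \qed

\medskip
\noindent{\bf Remark.} When $m=n^{3/4}$ and $\nu=|S|=|S'|=n^{1/2}$, both applications of Theorem \ref{th:rich} have $M\approx k^3$. For parabolas the theorem is false beyond this range. Indeed, the $k^3u^3$ parabolas with positive integer coefficients $\theta_1\le u$, $\theta_2\le ku$, $\theta_3\le k^2u$ each contain $k$ points of a grid with $M=3k^3u$ points, whereas $M^2/k^3=9k^3u^2$. Conjecture \ref{con:main} thus seems to require a different approach.

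\section{The proof of Theorem \ref{th:circles}}\label{sec:circles}

We may assume that the circle is the unit circle, that it contains $m$ points of $\pts$, that $(-1,0)\notin\pts$, and that $n$ is large. Consider the quadruples $(a,b,p,q)\in\pts^4$ with $\|ap\|=\|bq\|$ in which $a,b$ are on the circle and $p,q$ are not the origin. There are at least $m^2(n-1)^2/(n/5+1)\ge3m^2n$ of them. At most $2m^2n$ have $|p|=|q|$, because then $a,b,p$ place $q$ on two circles with different centers. So at least $m^2n$ have $|p|\ne|q|$.

We parametrize the circle by $a(s)=(1-s^2,2s)/(1+s^2)$. For a pair with $|p|\ne|q|$, put $c=(|p|^2-|q|^2)/2\ne0$. The distance from $a(s)$ to $p$ equals the distance from $a(t)$ to $q$ exactly when $(s,t)$ is a zero of
\[
F_{pq}(s,t)=(1+s^2)(1+t^2)\bigl(p\cdot a(s)-q\cdot a(t)-c\bigr).
\]
These polynomials lie in a fixed vector space of dimension five. The next lemma is a planar form of \cite[Lemma 4.1]{SZZ}.

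\begin{lemma}
The polynomials $F_{pq}$ are irreducible over $\CC$, and no two of them are proportional.
\end{lemma}

\begin{proof}
If $F_{p'q'}=\lambda F_{pq}$, then $(p',q',c')=\lambda(p,q,c)$. The definition of $c'$ then gives $c'=\lambda^2c$, so $\lambda=1$.

Write $e(s)=1+s^2$ and $g(s)=e(s)(p\cdot a(s)-c)$. These polynomials are coprime, since $g(\pm i)=2(p_x\pm ip_y)\ne0$. We have
\[
F_{pq}=(g+q_xe)t^2-2q_ye\,t+(g-q_xe).
\]
As $q\ne0$, the three coefficients have no common root. So if $F_{pq}$ is reducible, its discriminant $4(|q|e-g)(|q|e+g)$ is a square in $\CC[s]$. The two factors are coprime, so each is a square. The discriminant of $g\pm|q|e$ is $4(|p|^2-(c\mp|q|)^2)$, and it vanishes for both signs only if $c|q|=0$. This is a contradiction.
\end{proof}

The polynomials with finitely many real zeros contribute $O(n^2)$ quadruples. To the others we apply Theorem \ref{th:SZ}, with $s=4$, with $m^2$ points, and with at most $n^2$ curves. We obtain
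\[
m^2n=O_\eps\left(mn^{7/4+\eps}+m^{4/3}n^{4/3}+n^2\right),
\]
and hence $m=O_\eps(n^{3/4+\eps})$. \qed

\section{The proof of Theorem \ref{th:rich}}\label{sec:rich}

Throughout this section, the curves belong to one of the two families in \eqref{eq:families}. We want to show that if each of $N$ curves takes part in lenses at about $k$ different places, then $N\ge k^{3-o(1)}$. Suppose that this is known with some exponent $\alpha<3$. We split the curves into classes, and use the known bound to show that a short interval contains few lenses within a class. Between two classes that have few internal lenses, a bound of Szemer\'edi--Trotter type is available. Playing these two facts against each other improves $\alpha$.

Except in Section \ref{ssec:final}, we assume that the parameters of the curves are generic. In particular, no two curves are tangent, no three are concurrent, and no two meet above an end of any interval under discussion.

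\subsection{Lenses over one interval}

In the next two lemmas, $R$ and $B$ are disjoint sets of curves defined on a closed interval $I$, with $|R|+|B|\le N$. We call their members red and blue, and a \emph{red-blue lens} is a lens whose lower curve is red and whose upper curve is blue.

\begin{lemma}\label{le:ST}
Suppose that no two curves of the same color form a lens in $I$. Let $I_1,\dots,I_q$ be disjoint closed subintervals of $I$, listed from left to right. Let $E$ be a set of red-blue lenses, each in one of the $I_t$, such that those in each $I_t$ form a matching. Then, for every $\eps>0$,
\[
|E|=O_\eps\left(N^\eps\left((|R||B|)^{2/3}+|R|+|B|\right)\right).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{le:dominance}, we may assume that every red curve is below every blue curve at both ends of $I$. Curves of the same color cross at most once over $I$, which has the following consequence for $r,r'\in R$ and $b,b'\in B$.
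\begin{itemize}
\item[$(*)$] Suppose that $r'\le b<r\le b'$ at one point of $I$, and that $r\le b'<r'\le b$ at another. Then at the left end of $I$ we have $r>r'$ if and only if $b<b'$.
\end{itemize}
It follows that there is no $4$-cycle of red-blue lenses in which consecutive lenses have disjoint ranges. Indeed, we could apply $(*)$ to points in the ranges of either pair of opposite lenses, and the two conclusions are contradictory. In particular, $E$ has no $4$-cycle.

For $Z\subset I$, say that $r$ \emph{exceeds} $b$ if $r(x)>b(x)$ for some $x\in Z$. We claim that, for a given $Z$, it suffices to prove the lemma when this relation holds for all pairs or for none. We first represent the relation by points and pseudo-lines, as in \cite{KP}. List the blue curves from highest to lowest at the left end of $I$. Go through the red curves from lowest to highest at that end. For each, move the blue curves that it exceeds to the front of the list, keeping the order within the two parts. By $(*)$, two blue curves change their relative order at most once. Draw the successive lists on vertical lines, from bottom to top, and interpolate linearly. The blue curves become graphs that pairwise cross at most once, and each red curve becomes a point that lies above exactly the graphs that it exceeds.

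Let $u=|R|$ and $v=|B|$. If $u\ge v^2$ or $v\ge u^2$, the absence of $4$-cycles gives $|E|=O(u+v)$. Otherwise, take a cutting with a large constant $\rho$, and split the points in each region into groups of size at most $\lceil u/\rho^2\rceil$. A group has constant relation to the graphs below its region, and also to those above it. We recurse on the group and the graphs that cross its region. After $i$ rounds there are at most $(C\rho^2)^i$ subproblems, for an absolute constant $C$, each with $O(u/\rho^{2i})$ red and at most $v/\rho^i$ blue curves. We stop when $\rho^i$ is within a factor $\rho$ of $(u^2/v)^{1/3}$. Each remaining subproblem then contains $O_\rho(v/\rho^i)$ lenses of $E$, again because there are no $4$-cycles. In each round, the expression $(u'v')^{2/3}+u'+v'$, summed over the sizes $(u',v')$ of the subproblems, is $O_\rho(C^i((uv)^{2/3}+u))$. Since $C^i=O(N^{\eps/2})$ when $\rho$ is large, the claim follows.

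We apply the claim with $Z=I$, and then with $Z$ equal to the complement in $I$ of the interiors of the $I_t$. We are left with the case in which every pair $(r,b)$ forms a lens in some interval $I_{t(r,b)}$. If $t(r,b)<t(r,b')$, then $b$ is below $b'$ at the left end of $I$. So $t(r,b)$ is a monotone function of $b$, in the order at that end, and in the same way it is a monotone function of $r$. For $(r,b)\in E$, let $\beta(r,b)$ be the number of $b'$ with $t(r,b')=t(r,b)$, and let $\varrho(r,b)$ be the number of $r'$ with $t(r',b)=t(r,b)$. Split $E$ into $O(\log^2N)$ parts, in each of which $\beta\in[\beta_0,2\beta_0)$ and $\varrho\in[\varrho_0,2\varrho_0)$ for some $\beta_0,\varrho_0$.

Suppose that, within one part, a lens $(r,b)$ is followed by three lenses on $r$ and preceded by three lenses on $b$. Let $(r,b')$ be the last of the former and $(r',b)$ the first of the latter. At least $2\beta_0$ blue curves lie between $b$ and $b'$ in the order, so $t(r',b')\ne t(r',b)$. Likewise $t(r',b')\ne t(r,b')$. We have found a $4$-cycle in which consecutive lenses have disjoint ranges, which is impossible. Hence each part has at most $3(|R|+|B|)$ lenses.
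\end{proof}

The second lemma says that a sparse lens graph is a union of small pieces. The peeling into layers in its proof follows Varadarajan \cite{Var}.

\begin{lemma}\label{le:local}
Suppose that each red curve is in at most $c\ge1$ red-blue lenses in $I$. For every $\eps>0$, these lenses can be covered by sets $R_i\times B_i$ with $|B_i|=O(c)$, so that each curve is in $O_\eps(N^\eps)$ of the sets $R_i,B_i$.
\end{lemma}

\begin{proof}
We may assume that $N$ is large, that $c\le N$, and, by Lemma \ref{le:dominance}, that every red curve is below every blue curve at both ends of $I$. Write $B(r)$ for the set of blue curves that $r$ crosses over $I$.

We first show that for any $V\subset B$, only $O(|V|)$ two-element sets have the form $B(r)\cap V$. If $r$ is somewhere above both curves of such a pair, they are the two lowest curves of $V$ there. The set of the two lowest curves changes only at a crossing with at most one curve below it. Each such crossing is a vertex of the lower envelope of a random half of $V$ with probability at least $1/8$, so there are $O(|V|)$ of them. Otherwise, $r$ rises above the lower envelope of $V$ over exactly two of its arcs, and we join these arcs by a chord. Two chords cannot interleave, since the corresponding red curves would cross three times. The chords thus form an outerplanar graph, and there are $O(|V|)$ of them.

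Now let $\lambda\ge1$, and let $U\subset R$ and $V\subset B$ satisfy $|B(r)\cap V|\le\lambda$ for all $r\in U$. Join two curves of $V$ if some $r\in U$ crosses both. If we sample $V$ with probability $1/(2\lambda)$, then a joined pair becomes a two-element set as above with probability at least $1/(8\lambda^2)$. So the graph has $O(\lambda|V|)$ edges, and the same bound holds for its induced subgraphs. By repeatedly removing the half of the vertices with the smallest degrees, we split $V$ into $O(\log N)$ layers, each of which induces a graph of maximum degree $O(\lambda)$.

Let $w=N^{\eps/3}$. In each layer $V'$, choose a random subset $S$, taking each curve with probability $\min\{1,w^2/\lambda\}$. With positive probability, $S$ meets every set $B(r)\cap V'$ of size at least $\lambda/w$, and each closed neighborhood in $V'$ contains $O(w^2)$ members of $S$. We take the closed neighborhoods in $V'$ of the members of $S$ as sets $B_i$. If $r\in U$ and $|B(r)\cap V'|\ge\lambda/w$, then one of them contains $B(r)\cap V'$, and we put $r$ in the corresponding $R_i$. We repeat the construction with the other curves of $U$, with $V'$, and with $\lambda/w$.

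Starting from $(R,B,c)$, the process ends after $O(1/\eps)$ rounds, when $\lambda<1$. Each red curve is used $(\log N)^{O(1/\eps)}$ times and each blue curve $O(w^2/\eps)$ times.
\end{proof}

\subsection{Systems of intervals}

Let $T$ and $J$ be positive integers. A \emph{$(T,J)$-system} consists of a finite set of curves and of closed intervals arranged in levels $1,\dots,J$. The intervals of one level are disjoint, and each interval of level $j+1$ is contained in an interval of level $j$, of which it is a \emph{child}. Each curve \emph{owns} some intervals on which it is defined: at most $T$ intervals of level $1$, at most $T$ children of each interval that it owns, and no others.

For an interval $I$ of the system, let $G_I$ be the graph on the owners of $I$ whose edges are the lenses in $I$. A \emph{packing} is a union of matchings, one in $G_I$ for each interval $I$ of level $J$. A curve is in at most $T^{J-j}$ lenses of a packing within one interval of level $j$. In particular, with $N$ curves a packing has at most $NT^J$ lenses. A small perturbation of the curves preserves a packing, so our genericity assumption loses nothing.

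\begin{proposition}\label{pr:main}
The following holds for every $\alpha<3$.
\begin{itemize}
\item[$\mathrm P(\alpha)$:] For every sufficiently large $J$ there is $\eta>0$ such that, for all sufficiently large $T$, every packing in a $(T,J)$-system with $N\le T^{\alpha J}$ curves has at most $NT^{J-\eta}$ lenses.
\end{itemize}
\end{proposition}

In the proof, $J$ is fixed, $T$ is large, and $N\le T^{3J}$. We write $X\lesssim Y$ if $X=O_{\eps,J}(T^\eps Y)$ for every $\eps>0$.

Given a packing, a \emph{block} at $I$ is a non-empty set $E$ of its lenses, all lying in $I$, such that the set $R$ of their lower curves is disjoint from the set $B$ of their upper curves. We again call these curves red and blue, and we set
\[
k_R=\frac{|E|}{|R|},\qquad k_B=\frac{|E|}{|B|},\qquad
\Theta=\frac{|E|^3}{|R|^2|B|^2}=\frac{k_R^2k_B}{|B|}=\frac{k_Rk_B^2}{|R|}.
\]
We use the following averaging principle. If a set $E$ of lenses is covered by blocks $E_i$ with $\sum|R_i|\le x$ and $\sum|B_i|\le y$, then one of them has
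\begin{equation}\label{eq:average}
k_R\ge\frac{|E|}{2x}\qquad\text{and}\qquad k_B\ge\frac{|E|}{2y}.
\end{equation}
This holds because some $i$ satisfies $|E_i|\ge|E|\bigl(|R_i|/(2x)+|B_i|/(2y)\bigr)$.

The quantity $\Theta$ measures by how much a block exceeds the bound of Lemma \ref{le:ST}. As long as lenses within a color are rare, it can be passed down to a child almost without loss.

\begin{lemma}\label{le:step}
Fix $\omega>0$ and let $T$ be large. Let $E$ be a block at an interval $I$ of level less than $J$. Suppose that each of its curves forms a lens in $I$ with fewer than $h$ curves of its own color, where $h\ge1$. Then there is a block $E'\subset E$ at a child of $I$ with
\[
k_R'\ge T^{-1-\omega}k_R\qquad\text{and}\qquad k_B'\ge T^{-1-\omega}k_B.
\]
If $|R|,|B|\ge T^4h$, we may also require that $\Theta'\ge T^{-\omega}\Theta$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:average}, by splitting $E$ among the children of $I$. So assume that $|R|,|B|\ge T^4h$, and put $w=T^{\omega/5}$.

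A \emph{piece} is a pair consisting of a curve and a child of $I$ that it owns. Its \emph{load} is the number of lenses of $E$ that use this curve and lie in this child. The red pieces of load less than $k_R/(4T)$ carry at most a quarter of $E$, and similarly for blue. By dyadic pigeonholing, there are positive numbers $t_R,t_B\le4T$ and a set $E_1\subset E$ with $|E_1|\gtrsim|E|$ whose red pieces have load in $[k_R/t_R,2k_R/t_R)$ and whose blue pieces have load in $[k_B/t_B,2k_B/t_B)$. From now on we consider only the pieces used by $E_1$. There are at most $t_R|R|$ red ones and $t_B|B|$ blue ones.

We will delete $\lesssim t_R|R|/w$ red pieces and $\lesssim t_B|B|/w$ blue pieces. This removes $\lesssim|E|/w$ lenses, so at least half of $E_1$ remains. We will cover what remains by blocks at the children, with each piece in $\lesssim1$ blocks, and with each block satisfying
\begin{equation}\label{eq:small}
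|B'|=O\left(\frac{w^3|B|}{t_R^2t_B}\right)\qquad\text{or}\qquad
|R'|=O\left(\frac{w^3|R|}{t_Rt_B^2}\right).
\end{equation}
By \eqref{eq:average}, one of these blocks has $k_R'\gtrsim k_R/t_R$ and $k_B'\gtrsim k_B/t_B$. Then \eqref{eq:small} gives $\Theta'\gtrsim\Theta/w^3$, which proves the lemma.

Suppose first that $t_R\le w$, and let $\lambda=\lceil w|B|/t_B\rceil$. Delete each blue piece that is crossed by more than $\lambda$ blue pieces over its interval. Two curves cross at most twice, so we delete at most $2|B|^2/\lambda\le2t_B|B|/w$ pieces. In each child, order the remaining blue pieces by their heights at its left end. If two of them cross, then every piece between them in this order crosses one of the two, so they are at most $2\lambda$ positions apart. The blue partners of a red piece cross one another, since their lenses with it have disjoint ranges. Take the windows of $4\lambda$ consecutive blue pieces that start at every $(2\lambda)$-th position, and assign each red piece to a window that contains all of its remaining partners. This gives blocks that satisfy the first bound in \eqref{eq:small}. The case $t_B\le w$ is symmetric.

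Now suppose that $t_R,t_B>w$. We apply Lemma \ref{le:sample} to the graphs of all red-blue lenses between pieces, one graph for each child. We let $H$ be the graph of lenses in $I$ within $R$ and within $B$, and we give the red and blue curves the respective caps
\[
c_1=\left\lceil\frac{w^3|B|}{t_R^2t_B}\right\rceil
\qquad\text{and}\qquad
c_2=\left\lceil\frac{w^3|R|}{t_Rt_B^2}\right\rceil.
\]
Both caps are at least $h$. The numbers of red and blue curves in the sample are independent, with expectations at most $t_Rt_B^2/w^3$ and $t_R^2t_B/w^3$. Lemma \ref{le:ST} applies to any subset of the sample that is independent in $H$. By concavity,
\[
\EE\mu\lesssim\frac{t_R^2t_B^2}{w^4}+\frac{t_Rt_B^2}{w^3}+\frac{t_R^2t_B}{w^3}\le\frac{3t_R^2t_B^2}{w^4}.
\]
So we delete at most $256c_2\,\EE\mu\lesssim t_R|R|/w$ red pieces and at most $256c_1\,\EE\mu\lesssim t_B|B|/w$ blue pieces. Each remaining red piece is in fewer than $c_1$ red-blue lenses with the remaining blue pieces of its child. Applying Lemma \ref{le:local} in each child gives the required blocks.
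\end{proof}

\subsection{The proof of Proposition \ref{pr:main}}

Two curves form at most one lens, so $\mathrm P(1/2)$ holds. We will show that, for $1/2\le\alpha<3$,
\[
\mathrm P(\alpha)\ \text{ implies }\ \mathrm P(\alpha'),\qquad\text{where}\quad
\delta=3-\alpha\quad\text{and}\quad\alpha'=\alpha+\delta^2/40.
\]
The iterates of this map converge to $3$, so this is enough. Note that $3-\alpha'\ge0.9\delta$.

Let $J$ be large, and set
\[
l=\lceil\delta J/20\rceil,\qquad L=T^l,\qquad N_0=T^{\alpha'J-3l},\qquad
h_j=\left\lceil N_0T^{1-\alpha j}\right\rceil,\qquad
j^*=\left\lceil\frac{\alpha'J-3l+1}{\alpha}\right\rceil.
\]
Then $h_j\le T^{3(j^*-j)}$ for $j\le j^*$, and in particular $h_{j^*}=1$. We have $j^*\ge l$ for large $J$, because $\alpha>(3+\alpha)\delta/20$. Also
\begin{equation}\label{eq:room}
J-l-j^*\ge\frac{\delta l-\delta^2J/40-1}{\alpha}-1\ge\frac{\delta^2J/40-1}{\alpha}-1\ge10.
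\end{equation}
Since $l$ is large, there is $0<\eta_0\le1$ that can serve as $\eta$ in $\mathrm P(\alpha)$ for every number of levels between $l$ and $J$. Put $\eta=\eta_0/4$. Suppose, for a contradiction, that a $(T,J)$-system with $N\le T^{\alpha'J}$ curves has a packing with more than $NT^{J-\eta}$ lenses. Then $N\ge T^{J-\eta}$. In each of the first three steps below we discard $o(NT^{J-\eta})$ lenses of the packing.

\paragraph{Classes.} Apply Theorem \ref{th:partition} to the parameters of the curves, obtaining a polynomial $g$ of degree $O(L)$. The curves whose parameters lie in one cell form a \emph{class}, and each class has at most $N/L^3\le N_0$ curves. Since the parameters are generic, only $O(L^3)$ of them are zeros of $g$. We discard the $O(L^3T^J)=O(NT^{J-1})$ lenses that use these curves.

\paragraph{Lenses within a class.} Fix a class $\Gamma$ and a level $j$ with $l\le j\le j^*$. Apply Lemma \ref{le:sample} to the restrictions to $\Gamma$ of the graphs $G_I$ of level $j$, with $c_1=c_2=h_j$ and with $H$ empty. The sample $S$ has $\EE|S|=|\Gamma|/(8h_j)\le T^{\alpha j-1}$. With the first $j$ levels it forms a $(T,j)$-system. We always have $\mu\le|S|T^j$, and $\mathrm P(\alpha)$ gives $\mu\le|S|T^{j-\eta_0}$ when $|S|\le T^{\alpha j}$. Hence
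\[
\EE\mu\le T^{j-\eta_0}\,\EE|S|+T^{j-\alpha j}\,\EE\left(|S|^2\right)\le3T^{j-\eta_0}\,\EE|S|.
\]
The lemma therefore makes $O(|\Gamma|T^{j-\eta_0})$ deletions. Whenever a curve is deleted from $G_I$, we discard its lenses in $I$, of which there are at most $T^{J-j}$. Over all classes and levels we lose $O_J(NT^{J-\eta_0})$ lenses. We have arranged the following.
\begin{itemize}
\item[$(**)$] Let $I$ have level $j\in[l,j^*]$. Among the curves that still have a lens of the packing in $I$, each forms a lens in $I$ with fewer than $h_j$ members of its class.
\end{itemize}
Since $h_{j^*}=1$, each remaining lens of the packing joins two different classes.

\paragraph{Few classes of partners.} Let $I$ have level $l$. Call a lens of the packing in $I$ \emph{tight} if, for each of its two curves $\gamma$, the cell of the other curve contains a point $\theta$ such that $f_\theta$ is tangent to $\gamma$ above an interior point of $I$. We show that few lenses are not tight.

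Apply Lemma \ref{le:dominance} to the owners of $I$, and let $(U,V)$ be one of the resulting pairs. At each end of $I$, choose a height that separates $U$ from $V$. Let $\Omega$ be the set of $\theta$ for which $f_\theta$ is defined on $I$ and is below these two heights. It is a union of at most two open polyhedra, bounded by at most four planes. So $\Omega\cap\{g\ne0\}$ has $O(L^3)$ components. Let $\sigma$ be one of them, and let $b\in V$. The function $\max_I(f_\theta-b)$ is continuous on $\sigma$, and it vanishes only when $f_\theta$ is tangent to $b$ above an interior point of $I$. So if $b$ forms a lens in $I$ with a curve whose parameter is in $\sigma$, and $\sigma$ contains no such tangent curve, then $b$ forms a lens in $I$ with every curve whose parameter is in $\sigma$. By Theorem \ref{th:complete}, $O((|U|+|V|)^{4/3})$ lenses of the packing arise in this way for each $\sigma$.

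The same argument applies with the roles of $U$ and $V$ exchanged. Each curve owns at most $L$ intervals of level $l$, so the total number of lenses that are not tight is $\lesssim L^4N^{4/3}$. We have $L^4N^{1/3}\le T^{4l+J-0.3\delta J}\le T^{J-2}$ for large $J$, so we may discard these lenses.

Now fix a curve $\gamma$, with parameter $\theta(\gamma)$. As in \cite[Lemma 3.1]{CZ}, we use the fact that the curves tangent to $\gamma$ form a ruled surface. Those tangent above $x$ have parameters $\theta(\gamma)+sv(x)$ with $s\in\RR$. Here $v(x)=(1,-2x,x^2)$ for parabolas, and
\[
v(x)=(x-\theta_3(\gamma))^2\bigl(-\gamma'(x),\ x\gamma'(x)-\gamma(x),\ 1\bigr)
\]
for hyperbolas. In both cases $v$ is a polynomial of degree at most two, so $g(\theta(\gamma)+sv(x))$ has degree $O(L)$. Remove from the $(x,s)$-plane the zeros of this polynomial, together with the at most $2L$ lines on which $x$ is an end of an interval of level $l$ owned by $\gamma$. What remains has $O(L^2)$ components. Each pair consisting of an interval $I$ of level $l$ and a class in which $\gamma$ has a tight partner in $I$ accounts for a different component. So there are $O(L^2)$ such pairs.

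We split the remaining lenses into blocks, according to the interval of level $l$ that contains them and the classes of their lower and upper curves. These blocks satisfy $\sum(|R|+|B|)=O(NL^2)$. By \eqref{eq:average}, one of them has $k_R,k_B\ge T^{J-2l-1/2}$. For this block,
\[
\Theta\ge\frac{T^{3(J-2l-1)}}{N_0}=T^{(3-\alpha')J-3l-3}\ge T^2.
\]

\paragraph{Descent.} Starting from this block, we apply Lemma \ref{le:step} at the levels $j=l,\dots,j^*-1$, with $\omega=1/(2J)$ and, by $(**)$, with $h=h_j$. The factors $T^{-\omega}$ multiply to at least $T^{-1/2}$. So the block at level $j$ has
\[
k_R,k_B\ge T^{J-l-j-1}.
\]
If $|R|,|B|\ge T^4h_j$ at level $j$, then $\Theta$ drops by a factor of at most $T^{\omega}$. Otherwise the next block has $\min\{|R'|,|B'|\}<T^4h_j\le T^{4+3(j^*-j)}$, and \eqref{eq:room} gives directly
\[
\Theta'\ge\frac{T^{3(J-l-j-2)}}{T^{4+3(j^*-j)}}=T^{3(J-l-j^*)-10}\ge T^2.
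\]
We thus reach level $j^*$ with a block for which $\Theta$, $k_R$, and $k_B$ are all at least $T$. By $(**)$, no two of its curves of the same color form a lens in its interval. Lemma \ref{le:ST}, applied with the intervals of level $J$, gives $\min\{\Theta,k_R,k_B\}\lesssim1$. This contradiction completes the proof. \qed

\subsection{From lenses to incidences}\label{ssec:final}

We now deduce Theorem \ref{th:rich}. We may assume that $k$ is a large integer. Fix $J$ large enough for $\mathrm P(3-\eps/2)$, and let $T=\lceil k^{1/J}\rceil$. Take any $N\le k^{3-\eps/2}$ curves, each containing at least $k$ points of $\ptss$. We show that
\begin{equation}\label{eq:goal}
N=O_\eps\left((\log k)^{O(J)}\left(\frac{M^2}{k^3}+\frac Mk\right)\right).
\end{equation}
The right-hand side is $o(k^{3-\eps/2})$, so \eqref{eq:goal} then holds for the set of all such curves.

On each curve take the $k$ leftmost points of $\ptss$, and consider the arcs between consecutive ones on the same branch. There are at least $k-2$ arcs on each curve. By repeatedly halving the set of $x$-coordinates of $\ptss$, we obtain a binary tree of closed intervals, of depth $O(\log k)$. We enlarge all of these intervals by the same small amount, so that each contains its $x$-coordinates in its interior, while intervals of the same depth remain disjoint. The \emph{home} of an arc is the smallest interval of the tree over which it lies. An arc spans the gap between the two halves of its home, so the arcs of one curve have different homes.

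Let $e$ be an arc of $\gamma$, whose home has depth $d$. For $1\le j\le J$, let $I_j(e)$ be the largest interval of the tree that contains the home of $e$ and contains at most $T^{J-j}$ homes of depth $d$ of arcs of $\gamma$. The \emph{type} of $e$ consists of $d$ and the depths of $I_1(e),\dots,I_J(e)$. We keep the arcs of the most common type. We then discard those for which the curve has a pole in $I_1(e)$, of which there are at most $T^{J-1}$ on each curve. There remain $\Omega_\eps(Nk/\log^{J+1}k)$ arcs.

Let each curve own, at level $j$, the intervals $I_j(e)$ of its remaining arcs. This is a $(2T,J)$-system. Indeed, if the depth increases from level $j$ to level $j+1$, then the parent in the tree of each $I_{j+1}(e)$ contains more than $T^{J-j-1}$ of the at most $T^{J-j}$ homes counted in $I_j(e)$. So there are fewer than $T$ such parents in $I_j(e)$. The same reasoning, with the root in place of $I_j(e)$, applies to level $1$.

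Group the remaining arcs according to their pairs of endpoints. Two arcs of one group have the same interval $I_J$, and their curves form a lens in it. Each curve has at most one remaining arc over each interval of level $J$. So pairing off the arcs within each group gives a packing, which misses at most one arc of each group. By Proposition \ref{pr:main}, this packing has $O_\eps(Nk^{1-\eta/J})$ lenses. Hence there are $\Omega_\eps(Nk/\log^{J+1}k)$ groups.

We finish as in Sz\'ekely \cite{Sze}. One arc from each group gives a drawing of a simple graph on $\ptss$, with at most $N^2$ crossings. By the crossing lemma,
\[
\frac{Nk}{\log^{J+1}k}=O_\eps\left(M+M^{2/3}N^{2/3}\right),
\]
which implies \eqref{eq:goal}. \qed

\end{document}
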